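\documentclass[a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\ov}[1]{\overline{#1}}
\newcommand{\wt}[1]{\widetilde{#1}}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\cW}{\mathcal W}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cP}{\mathcal P}
\newcommand{\Oh}{\mathcal O}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\Cyl}{\mathrm{Cyl}}

\begin{document}

\title{Solving equations is NP-complete in mapping class groups and in hyperbolic groups with torsion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
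Let $G$ be a hyperbolic group, possibly with torsion, or a finite index subgroup of the mapping class group of an orientable surface of finite type. Braid groups are an example. We show that every solvable system of equations over $G$ has a solution given by a straight-line program (SLP) of polynomial size, and that solvability is in NP. The problem is NP-complete when $G$ is not virtually abelian. We first compress solutions of twisted equations over graphs, with a bound independent of the length of the solution we start from. We then use canonical representatives to pass, in a group acting on a hyperbolic graph, to equations whose unknowns have bounded displacement. For mapping class groups this step is repeated on the curve graphs of subsurfaces.
\end{abstract}

\section*{Introduction}
Diekert, Kharlampovich and Mohajeri Moghaddam \cite{DKM} proposed to place the solvability of equations in NP for groups of negative curvature. Extending the approach of Plandowski and Rytter \cite{PR}, they showed that over a torsion-free hyperbolic or toral relatively hyperbolic group, a system of size $n$ with a solution of length $N$ has a solution given by an SLP of size polynomial in $n+\log N$. They conjectured that the NP bound holds for hyperbolic groups \cite[Rem.~5.7]{DKM}. Their results leave two things open: the term $\log N$, and torsion.

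The published bounds known to us are as follows. Equations in free groups can be solved in PSPACE \cite{DGH}. Quadratic equations in non-cyclic torsion-free hyperbolic groups are NP-complete \cite{KMTV}. In the presence of torsion, decidability is due to Dahmani and Guirardel \cite{DG}, who introduced twisted equations for this purpose. A PSPACE bound was obtained by Diekert and Elder \cite{DE} for virtually free groups and by Ciobanu and Elder \cite{CE} for hyperbolic groups. For mapping class groups and braid groups in general we know of no published algorithm. Even quasipositivity of braids, which is the solvability of one quadratic equation, is listed as open by Kegel and Ren \cite{KR}.

We remove the term $\log N$ and prove the NP bound for systems of equations in all hyperbolic groups (Theorem~\ref{thm:hyp}) and in mapping class groups (Theorem~\ref{thm:mcg}). In particular, shortest solutions have length $2^{n^{\Oh(1)}}$. The group is always fixed. We do not treat inequalities, and we do not settle the corresponding question for free monoids; see Remark~\ref{rem:open}.

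The first part of the paper concerns twisted equations. We run a version of Je\.z's recompression \cite{Jez} on a given solution. The number of steps is not controlled, but after passing to covers all but polynomially many steps are homotopy equivalences. An arbitrarily long sequence of such steps can be replaced by one small map. The reason is that the complex which describes the sequence, a relative of Guirardel's core \cite{Gui}, is a surface away from a small set.

In the second part we transfer this result to groups acting on hyperbolic graphs, which need not be locally finite. The outcome is a system of \emph{polynomial} size whose unknowns move a base vertex by a bounded amount. For a hyperbolic group these unknowns can be guessed. For a mapping class group they are bounded products of elements of curve stabilizers, and we continue by induction on the surface.

\section{Preliminaries}
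\subsection{Equations and straight-line programs}
A system of equations over a finitely generated group is a finite list of equalities between words in generators, variables and their inverses. Its size is its total length. A \emph{straight-line program} (SLP) is a list of rules, each defining a new word as a letter or as a product of two earlier words or their inverses. Its size is the number of rules. Sizes add up when one SLP is substituted into another. One can decide in polynomial time whether an SLP represents $1$ in a free group, the alphabet being part of the input; see \cite{Loh} and \cite[Sec.~2]{DKM}.

\subsection{Twisted equations}
Until the end of Section~\ref{sec:comp} we fix a finite group $Q$. Constants and polynomials may depend on $Q$, but on nothing else. A \emph{$Q$-graph} is a graph $\Lambda$, possibly infinite or disconnected, on which $Q$ acts. Paths are words in oriented edges, $\ov w$ is the reverse of $w$, and $\simeq$ denotes homotopy. A \emph{map} of $Q$-graphs is equivariant and sends vertices to vertices and edges to paths. An SLP over a $Q$-graph is assumed to contain the translates of all its rules.

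Elements of $Q$ may reverse edges. When we speak of maps, of fixed subgraphs $\Lambda^F$ with $F\le Q$, or of formal solutions, such edges are understood to be subdivided at their midpoints.

A \emph{twisted system} $\cS$ over $\Lambda$ has variables $X$, each with a prescribed initial and terminal vertex. Its equations are of the form $L=R$, where $L$ and $R$ are composable products of edges (the \emph{constants}) and of symbols $qX$, $q\ov X$ with $q\in Q$. A solution $\sigma$ assigns paths to the variables such that $\sigma(L)\simeq\sigma(R)$ relative to the end points. Let $C(\cS)$ be the smallest $Q$-invariant subgraph containing all vertices and edges mentioned in $\cS$.

Nothing is assumed about $\Lambda$, so two prescribed vertices may be far apart. We therefore allow a long path to be named by a single new edge.

\begin{definition}
An \emph{extension} for $\cS$ is a finite $Q$-graph $D\supseteq C(\cS)$ together with a map $D\to\Lambda$ which is the identity on $C(\cS)$. A \emph{formal solution} is an extension $D$ together with an SLP for a solution of $\cS$ in the graph $D$. Its size is the number of cells of $D$ plus the size of the SLP.
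\end{definition}

We say that $\cS'$ \emph{yields $\cS$ at cost $k$} if every formal solution of $\cS'$ gives one of $\cS$ whose size is larger by at most $k$.

\begin{lemma}\label{lem:transfer}
Let $\cS$ and $\cS'$ be systems over $\Lambda$ and $\Lambda'$. Let $D$ be an extension for $\cS$, and let $\psi:C(\cS')\to D$ be a map whose composition with $D\to\Lambda$ extends to $\Lambda'$. Suppose that substitutions $X\mapsto a_XXb_X$ or $X\mapsto a_X$, with paths $a_X,b_X$ in $D$, turn the equations of $\cS$ into those of $\psi(\cS')$, up to conjugation and homotopy of constant paths. If $D$ and an SLP for $\psi$ and all $a_X,b_X$ have size at most $k$, then $\cS'$ yields $\cS$ at cost $\Oh(k)$.
\end{lemma}
\begin{proof}
Let a formal solution of $\cS'$ use $D'$. Attach the cells of $D'\setminus C(\cS')$ to $D$ by means of $\psi$, and map them to $\Lambda$ through $\Lambda'$. This is an extension for $\cS$, and $\psi$ extends to a map from $D'$ into it. Apply this map to the solution and substitute.
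\end{proof}

\section{Shortening homotopy equivalences}
\subsection{Surfaces with finite monodromy}
Let $\Sigma$ be a compact connected surface, not necessarily orientable, with boundary loops $d_0,\dots,d_b$. Each $d_j$ is based at a marked point of its boundary circle. Let $\Pi$ be the fundamental groupoid on these points. A \emph{cut system} is a family of arcs between marked points, with disjoint interiors, which cuts $\Sigma$ into one disc. It has $k=1-\chi(\Sigma)$ arcs. The arcs and the $d_j$ generate $\Pi$, and the boundary word $W$ of the disc is the only defining relator.

The proof of the next lemma adapts the stabilization arguments of Dunfield and Thurston \cite[Sec.~6]{DT} and of Conway and Parker \cite[Appendix]{FV}.

\begin{lemma}\label{lem:surface}
Let $H$ be a fixed finite group, $\mu:\Pi\to H$ a morphism, and $A,A'$ cut systems. There is an automorphism $\theta$ of $\Pi$, fixing the marked points and all $d_j$, such that $\mu\theta=\mu$ and $\theta(A')$ has an SLP of size polynomial in $k$ over $A\cup\{d_0,\dots,d_b\}$.
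\end{lemma}
\begin{proof}
The $d_j$ determine local orientations at the marked points. Replacing $H$ by $H\times\mathbb Z/2$, we may assume that $\mu$ records whether a path respects them. We call values of $\mu$ \emph{labels}. The \emph{type} of a cut system is the cyclic word $W^{\pm1}$ together with the labels of the arcs, up to renaming and reversing arcs. Two cut systems of the same type differ by an automorphism which fixes the $d_j$ and preserves $\mu$.

A \emph{move} replaces a cut system by another one such that each is expressed in the other, and the $d_j$, by words of length $\Oh(k)$. Any two cut systems are connected by moves. Indeed, complete both to triangulations and connect these by flips \cite{Hat}. Consecutive triangulations share a cut system, and every arc disjoint from a cut system is a factor of its word $W$.

We show that from every type polynomially many moves lead into one fixed set of polynomially many types. Points far apart on a shortest path between types must then lead to different members of this set. So shortest paths have polynomial length, and the lemma follows.

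By the cut-and-paste classification of surfaces, polynomially many moves give $W=d_0F_1\cdots F_r$. Here each factor is a handle $[a,a']$, a crosscap $c^2$, or a hole $zd_j^{\pm1}z^{-1}$, and there are at most two crosscaps. The sign in a hole is determined by $\mu(z)$. Adjacent factors can be exchanged in one move. The generators of one of them, which we may choose, are kept, and the other factor is conjugated.

A \emph{block} is either a handle with two trivial labels, or $|H|$ consecutive holes with the same pair $(\mu(z),\mu(d_j))$. The product of a block has trivial label. Hence a block can be moved past any factor without changing any label.

All but boundedly many factors can be collected into blocks. For holes this is the pigeonhole principle: bring $|H|$ holes with equal pairs together, conjugating the factors in between. For handles, bring a large constant number of them together. Their loops $a_i$ can be oriented so that every product $a_i\cdots a_j$ is a simple non-separating loop. Among $|H|$ handles one such product has trivial label, and we make it the first generator of a handle in the subsurface they span. Repeating this gives $|H|$ handles with $\mu(a_i)=1$. The same argument for their loops $a_i'$ gives a simple loop with trivial label which crosses some $a_i$ once. These two loops span a block. All this happens in a subsurface of bounded genus, where only finitely many labellings exist, so it takes boundedly many moves.

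Let $H_0$ be the group of labels of loops at the marked point of $d_0$. The \emph{kernel part} consists of the remaining factors and of at most $|H|$ blocks, chosen so that the labels of its loops generate $H_0$. Its size is bounded. Place any other block of holes next to it. This block is a disc with holes, joined to the base point by an arc, and the boundary of the disc has trivial label. Push the disc around a loop $g$ in the kernel part. This leaves the labels of the kernel part unchanged and multiplies the labels $\mu(z)$ of the block on the left by $\mu(g)$. Every element of $H_0$ is obtained from a loop of bounded length. The coset $H_0\mu(z)$ depends only on the index $j$ of the hole. So we can arrange that, outside the kernel part, $\mu(z)$ is a fixed representative of this coset.

Finally, sort the blocks by their labels, and sort holes with equal labels by their indices. For the latter, $zd^{\epsilon}z^{-1}$ and $z'd'^{\epsilon}z'^{-1}$ are exchanged by replacing $z'$ with $zd^{\epsilon}z^{-1}z'd'^{-\epsilon}$, which has the same label as $z'$. The type is now determined by the kernel part, including the indices of its holes. There are $k^{\Oh(1)}$ possibilities.
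\end{proof}

\begin{corollary}\label{cor:quad}
Let $\wt\Sigma$ be a compact surface glued from polygons with $m$ sides in total, all vertices lying on the boundary. Let $Q$ act on $\wt\Sigma$, permuting the polygons, so that an element which fixes a point fixes its component pointwise. Let $p:\wt\Sigma\to\Gamma$ be an equivariant continuous map to a $Q$-graph which sends vertices to vertices. Assume that $p$ is transverse to the midpoints of edges, and that their preimage consists of at most $m$ arcs. Then $p|\partial\wt\Sigma$ extends to a map from the $1$-skeleton to $\Gamma$ which sends the boundaries of all polygons to null-homotopic loops and has an SLP of size polynomial in $m$.
\end{corollary}
\begin{proof}
It suffices to treat one component in each orbit. Its stabilizer, modulo the subgroup $F$ acting trivially, is a group $H$ which acts freely, and $p$ takes values in $\Gamma^F$. Let $\Sigma$ be the quotient, with marked points chosen among the vertices. Choosing lifts of the marked points gives the monodromy $\mu:\Pi\to H$.

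Slide the ends of the interior edges along $\partial\Sigma$ to the marked points and delete arcs until a cut system $A'$ remains. Every interior edge is a word of length $\Oh(m)$ in $A'$ and boundary edges. Next take the images in $\Sigma$ of the arcs over midpoints, add $\Oh(m)$ disjoint arcs to cut $\Sigma$ into discs, and again slide and delete. This gives a cut system $A$ whose lifts are sent by $p$ to paths of length $\Oh(m)$.

The automorphism $\theta$ of Lemma~\ref{lem:surface} preserves $\mu$. It therefore lifts to an $H$-equivariant automorphism of the fundamental groupoid of the component which fixes all boundary paths. Compose this lift with $p$.
\end{proof}

\subsection{Homotopy equivalences of graphs}
In the next statement no bound is assumed for $f$ or for the given homotopy.

\begin{proposition}\label{prop:short}
Let $\Gamma'$, $\Gamma$ and $P$ be $Q$-graphs with at most $m$ cells, the action on $P$ being free. Let $c':P\to\Gamma'$ and $c:P\to\Gamma$ be maps whose edge images have total length at most $m$. Suppose that some map $f:\Gamma'\to\Gamma$ is a homotopy equivalence and that $fc'$ is equivariantly homotopic to $c$. Then there are a map $\psi:\Gamma'\to\Gamma$ and an equivariant family of paths $\eta_x$, indexed by the vertices of $P$, such that
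\[
c(y)\simeq\eta_x\,\psi(c'(y))\,\ov{\eta_{x'}}\qquad\text{for every edge $y$ of $P$ from $x$ to $x'$,}
\]
and such that $\psi$ and the $\eta_x$ have an SLP of size polynomial in $m$.
\end{proposition}
\begin{proof}
Let $\cP$ be the space of triples $(u',u,[w])$ with $u'\in\Gamma'$, $u\in\Gamma$, and $[w]$ a homotopy class of paths from $f(u')$ to $u$. It covers a union of components of $\Gamma'\times\Gamma$, so it is a square complex, and $Q$ acts on it. Let $p':\cP\to\Gamma'$ and $p:\cP\to\Gamma$ be the projections. The fibres of both are trees, because $f$ is a homotopy equivalence. Edges in the fibres of $p'$ are called \emph{vertical}, the others \emph{horizontal}. The given homotopy defines a map $\gamma$ from $P$ to the $1$-skeleton of $\cP$: the path $\gamma(y)$ follows $c'(y)$ horizontally and then $c(y)$ vertically. Thus $p'\gamma=c'$ and $p\gamma=c$.

\emph{A complex of rectangles.} For each vertex or edge $s$ of $\Gamma'$ let $T_s$ be the fibre of $p'$ over $s$, or over its midpoint. Choose, equivariantly, a vertex $o_s\in T_s$ fixed by the stabilizer of $s$. For an edge $e$ let $B_e\subseteq T_e$ be the subtree spanned by $o_e$ and $\gamma(P)\cap T_e$. For a vertex $v$ let $B_v\subseteq T_v$ be spanned by $o_v$, by $\gamma(P)\cap T_v$, and by the copies of the $B_e$ for the edges at $v$. Let $\cB\subseteq\cP$ be the union of all $B_v$ and $e\times B_e$.

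Divide each $B_e$ into segments at its spanning points and branch points. This divides $e\times B_e$ into \emph{rectangles}. Divide each $B_v$ at $o_v$, at its branch points, at the vertices of $\gamma(P)$, and at the corners of rectangles. We call the pieces \emph{items}. There are $\Oh(m)$ rectangles and items, although an item may contain very many edges. An element of $Q$ which preserves an item or a rectangle fixes it pointwise, since it fixes the corresponding $o_s$.

The points $o_s$, joined inside the trees $B_v$, define a map $j:\Gamma'\to\cB$. Joining $\gamma(x)$ to $jc'(x)$ inside $B_{c'(x)}$ gives a homotopy from $\gamma$ to $jc'$ in $\cB$. Each of these paths consists of $\Oh(m)$ items and horizontal edges. It therefore suffices to assign paths in $\Gamma$ to the items, equivariantly and by a small SLP, subject to the following conditions. We keep the values of $p$ on end points of items, on horizontal edges and on $\gamma(P)$, and the boundaries of rectangles must become null-homotopic.

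\emph{Collapsing.} Suppose that an item outside $\gamma(P)$ lies on exactly one side of a rectangle. Delete the orbit of this item and of this rectangle. The two have the same stabilizer, so no other item of the orbit lies on the rectangle. The value of the item can thus be recovered, equivariantly and with $\Oh(m)$ rules, from the rest of the boundary. Repeat this as long as possible.

Now consider the preimage under $p$ of the midpoints of edges, within the remaining rectangles. It is a finite graph $\mathcal F$ whose vertices are vertical edges and whose edges are squares of $\cP$. It is a forest, since the fibres of $p$ are trees. All its leaves are edges of $\gamma(P)$, so there are at most $m$ leaves. Hence the vertices of degree at least $3$ have total degree $\Oh(m)$. If an element of $Q$ fixes a vertex of degree $2$ and swaps its neighbours, then this vertex is the centre of its component. There are at most $m$ such vertices.

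An item outside $\gamma(P)$ is called \emph{free} if it lies on no remaining rectangle. It is called \emph{regular} if it lies on exactly two sides of remaining rectangles and its stabilizer does not swap them. By the count above, all other remaining items have total length $\Oh(m)$, even when counted once for each side containing them. On these we keep the values of $p$. A free item with stabilizer $F$ is sent by $p$ into $\Gamma^F$. We assign to it a simple path in $\Gamma^F$ with the same end points.

\emph{The surface.} Glue disjoint copies of the remaining rectangles along the regular items, and cut off small neighbourhoods of the end points of all items. We obtain a surface $\wt\Sigma$. We let $p$ be constant on the new boundary arcs. An element of $Q$ fixing a point of $\wt\Sigma$ fixes a rectangle, hence all rectangles glued to it, hence the component. The preimage of the midpoints in $\wt\Sigma$ contains no circle, because $\mathcal F$ is a forest. It consists of $\Oh(m)$ arcs, because their ends lie on items which are neither free nor regular. Corollary~\ref{cor:quad} now provides the values of the regular items.
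\end{proof}

\section{Compression for twisted equations}\label{sec:comp}
\subsection{One step of recompression}
Call a solution $\sigma$ \emph{literal} if no $\sigma(X)$ is empty and, for each equation, $\sigma(L)$ and $\sigma(R)$ are the same reduced path. We assume that every variable occurs in an equation. The next lemma is an equivariant form of one phase of \cite{Jez}. Factors of bounded period play the role of blocks of one letter, as in \cite{DE}.

\begin{lemma}\label{lem:step}
Let $\cS$ have a literal solution $\sigma$, at most $n$ equations, at most $n$ occurrences of variables, and $m$ occurrences of constants. There are a system $\cS'$ over a $Q$-graph $\Lambda'$, a literal solution $\sigma'$, and a map $\varphi:\Lambda'\to\Lambda$ with the following properties.
\begin{enumerate}
\item The system $\varphi(\cS')$ arises from $\cS$ by replacing each variable $X$ either by $\sigma(X)$ or by $a_XXb_X$. In the second case $\sigma(X)=a_X\,\varphi(\sigma'(X))\,b_X$ and $|\sigma'(X)|<|\sigma(X)|$.
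\item There are at most $\frac{39}{40}m+\Oh(n)$ occurrences of constants in $\cS'$.
\item The system $\cS'$ yields $\cS$ at a cost polynomial in $n+m$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $d=4|Q|$. A path $e_1\cdots e_\ell$ is \emph{periodic} if $e_i=e_{i+d}$ whenever both are defined. For an equation consider $w=\sigma(L)=\sigma(R)$ and its positions $0,\dots,|w|$. The \emph{window} $w_i$ is the subpath of length $2d$ centred at position $i$, if it exists. The \emph{colour} of $i$ is the orbit of $w_i$ under $Q$ and reversal. The position is called periodic if its window is.

If $i-1$, $i$ and $i+1$ have the same colour, then $i$ is periodic. Indeed, if $w_{i+1}$ or $w_{i-1}$ equals $qw_i$, then $w_i$ has period $|Q|$. Otherwise both are translates of $\ov{w_i}$. Then $w_{i+1}=qw_{i-1}$ for some $q$, and $w_i$ has period $2|Q|$.

Select each colour independently with probability $1/2$. A position $i$ at distance at least $d+2$ from the ends is \emph{erased} in two cases:
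\begin{itemize}
\item $i$ is periodic;
\item none of $i-1,i,i+1$ is periodic, and $i$ belongs to a maximal interval of positions with selected colours which has at most two elements.
\end{itemize}
All other positions are \emph{cuts}. The rule is invariant under $Q$ and reversal, and it depends only on the neighbourhood of radius $d+2$. The path between consecutive cuts is periodic: either all its inner positions are periodic, or its length is at most $3$. Among five consecutive positions away from the ends, some position is erased with probability at least $1/8$. This is clear if one of them is periodic. Otherwise the middle one lies in a maximal interval of constant colour with at most two elements. It is erased if this colour is selected and the two neighbouring colours are not.

Let $\Lambda'$ have the vertices of $\Lambda$ and one oriented edge for each non-empty reduced path, and let $\varphi$ be the obvious map. The cuts turn $w$ into a reduced path in $\Lambda'$. If $|\sigma(X)|\ge2d+4$, write $\sigma(X)=aMb$ with $|a|=|b|=d+2$. The cuts in $M$ are the same in all occurrences of $X$. If there are at least two, write $M=uM'v$, where $M'$ runs from the first cut to the last, and let $\sigma'(X)$ be $M'$ read in $\Lambda'$. If there are fewer, write $M=uv$ with no cut in the interior of $u$ or $v$. In this case, and also if $|\sigma(X)|<2d+4$, the variable is dropped. The edges of $\Lambda'$ outside the parts $M'$ are the constants of $\cS'$. This gives the first assertion. Outside the $M'$, each occurrence of a variable contains boundedly many cuts. So the second assertion holds in expectation, and hence for some selection.

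Each occurrence of a constant $z$ in $\cS'$ expresses $\varphi(z)$ as a product of translates of the pieces $u,v$, their reverses, and further single edges. There are $\Oh(n+m)$ single edges in total. A periodic path of length at least $2d$ can be changed to any length at least $2d$ in the same class modulo $d$, by inserting or deleting periods. This commutes with $Q$ and with reversal. Take one unknown in $\mathbb N$ for the number of extra periods in each such piece, and one for each orbit, under $Q$ and reversal, of such constants $z$. The product expressions remain true as long as lengths match. This is a linear system of size polynomial in $n+m$, and $\sigma$ solves it. So it has a solution in $\mathbb N$ with polynomially many bits \cite{Pap}.

Let $\psi:\Lambda'\to\Lambda$ be $\varphi$ with these new lengths on the orbits concerned, and change the pieces $u,v$ accordingly. A periodic path uses at most $d$ different edges and has an SLP of logarithmic size. Lemma~\ref{lem:transfer} gives the third assertion.
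\end{proof}

\subsection{Formal solutions of polynomial size}
\begin{theorem}\label{thm:twisted}
For every finite group $Q$ there is a polynomial $p$ such that every solvable twisted system of size $n$, over any $Q$-graph, has a formal solution of size at most $p(n)$.
\end{theorem}
\begin{proof}
With $\Oh(n)$ new variables we may assume that all equations are of the form $X=e$ or $UVW=1$. Reduced values of $U,V,W$ form a tripod. So we replace the second kind by $U=A\ov B$, $V=B\ov E$, $W=E\ov A$ with new variables $A,B,E$. After removing variables with empty value we have a system with a literal solution.

The \emph{skeleton} of a system is the following graph $K$ with free $Q$-action. For each variable $X$ and $q\in Q$ it has an edge $qX$ with two vertices of its own. For each translate of an equation it has an initial and a terminal vertex. Each side of this equation becomes a path between them: we add one new edge for each maximal, possibly empty, string of constants. Let $P\subseteq K$ consist of all vertices and of these new edges. A solution defines a map $s:K\to\Lambda$, and $s|P$ describes the system.

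For each component of $K$ take the connected cover of a component of $\Lambda$ which corresponds to the image of its fundamental group. The disjoint union $\widehat\Lambda$ of these covers receives a lift $\widehat s$ of $s$, which is bijective on components and surjective on fundamental groups. By uniqueness of lifts, $Q$ acts on $\widehat\Lambda$ so that $\widehat s$ and the covering are equivariant. Thus $\widehat s$ defines a system over $\widehat\Lambda$, of the same size and with a literal solution of the same length. By Lemma~\ref{lem:transfer} it yields the given system at linear cost.

Apply this lifting, then Lemma~\ref{lem:step}, then the lifting again, and so on. We obtain lifted systems $\cS_0,\cS_1,\dots$ over graphs $\Lambda_0,\Lambda_1,\dots$, with solutions $s_i$ and maps $f_i:\Lambda_{i+1}\to\Lambda_i$. All $\cS_i$ have size $\Oh(n)$. The solutions get shorter, so we reach a system without variables. It has a formal solution of size $\Oh(n)$. Each $\cS_{i+1}$ yields $\cS_i$ at polynomial cost.

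In $\Oh(n)$ steps a variable is dropped. In every other step the skeleton $K$ is unchanged, and the paths $a_X,b_X$ give an equivariant homotopy $f_is_{i+1}\simeq s_i$. Hence $f_i$ is bijective on components and surjective on fundamental groups. The first Betti numbers therefore satisfy
\[
b_1(\Lambda_i)\le b_1(\Lambda_{i+1})\le b_1(K)\in\Oh(n).
\]
Finitely generated free groups are Hopfian. So $f_i$ is a homotopy equivalence if the first inequality is an equality. Consequently, apart from $\Oh(n^2)$ exceptional steps, the sequence consists of $\Oh(n^2)$ intervals on which $K$ is constant and all $f_i$ are homotopy equivalences.

Consider such an interval, from $\cS_i$ to $\cS_j$. Let $\Gamma\subseteq\Lambda_i$ be the smallest deformation retract containing $C(\cS_i)$, which meets every component. It is a finite invariant subgraph, and the retraction is equivariant. Its leaves lie in $C(\cS_i)$ and $b_1(\Gamma)\in\Oh(n)$. Forget the vertices of degree $2$ outside $C(\cS_i)$, except for midpoints of arcs which $Q$ reverses. Then $\Gamma$ is an extension for $\cS_i$ with $\Oh(n)$ cells. Define $\Gamma'\subseteq\Lambda_j$ in the same way. Apply Proposition~\ref{prop:short} to $c=s_i|P$, $c'=s_j|P$ and the map induced by $f_i\cdots f_{j-1}$. By Lemma~\ref{lem:transfer}, with the paths $\eta_x$ at the two ends of each variable, $\cS_j$ yields $\cS_i$ at polynomial cost. The sum of the costs of all intervals and exceptional steps is polynomial.
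\end{proof}

\section{Groups acting on hyperbolic graphs}\label{sec:act}
Let a finitely generated group $G$ act on a connected hyperbolic graph $\cX$ of infinite diameter, with finitely many orbits of vertices. Let $Z$ be a finitely generated free abelian normal subgroup which acts trivially and whose centralizer has finite index. Put $\ov G=G/Z$. We fix a vertex $o$ and write $|g|=d(o,go)$. Balls are denoted by $B(x,r)$ and Gromov products by $(y|z)_x$. From now on constants may depend on these data.

\begin{definition}
The action is \emph{admissible} if it satisfies three conditions.
\begin{enumerate}
\item[(A)] For some $L_0$, the subgroups of $\ov G$ which fix two vertices at distance at least $L_0$ have bounded finite order.
\item[(B)] There is an invariant family of geodesics, called \emph{tight}, which joins any two vertices and is closed under reversal and subpaths. For every $\rho$ there are $K$ and $L$ such that, if $d(c,a),d(c,b)\ge L$, at most $K$ vertices of $B(c,\rho)$ lie on tight geodesics from $B(a,\rho)$ to $B(b,\rho)$.
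\item[(C)] For every $r$ there is an $r'$ such that, if a finite subgroup $F\le\ov G$ moves each of two vertices $v,w$ by at most $r$, then $d(v,gw)\le r'$ for some $g$ normalizing $F$.
\end{enumerate}
\end{definition}
Throughout this section the action is admissible.

\subsection{Cylinders}
Sliced cylinders were introduced by Rips and Sela \cite{RS} and carried over to curve graphs by Dahmani and Fujiwara \cite{DF}. We give a construction which needs only (B). It combines their slices with averaging in the manner of Mineyev \cite{Min}.

\begin{lemma}\label{lem:cyl}
Given $n\ge2$ triples of vertices, one can assign equivariantly to every pair $(x,y)$ a finite set $\Cyl(x,y)$, partitioned into a sequence of non-empty \emph{slices}, such that the following holds with bounds independent of the triples and of $n$.
\begin{enumerate}
\item Exchanging $x$ and $y$ reverses the sequence.
\item Each sphere around $x$ contains boundedly many points of $\Cyl(x,y)$, and slices have bounded diameter. In the sequence formed by $x$, the slices and $y$, consecutive terms are at bounded distance.
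\item There is an $h\in\Oh(\log n)$ such that, for each ordering $(x,y,z)$ of a given triple, the sequences for $(x,y)$ and $(x,z)$ have a common prefix which contains all their slices meeting $B(x,(y|z)_x-h)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose an integer $\delta\ge1$ such that triangles are $\delta$-thin and the four-point inequality holds with $\delta$. Take $K$ and $L\ge100\delta$ from (B) for $\rho=10\delta$.

For vertices $v,x$ define a random walk from $x$ towards $v$. It stops at a vertex $a$ if $d(v,a)<2L$. Otherwise put $k=\lfloor d(v,a)/L\rfloor-1$. The walk moves to a uniformly chosen vertex among those at distance $kL$ from $v$ on tight geodesics from $v$ to $B(a,2\delta)$. By thinness and induction, after each step the walk is within $\delta$ of the point of any geodesic $[v,x]$ at the same distance from $v$. By (B), each step has at most $K$ outcomes. Let $m(v,x)$ be the distribution of the final vertex.

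Suppose that $(y|z)_v\ge(k+2)L$, and let $p_i$ be the point at distance $iL$ from $v$ on a tight geodesic $[v,y]$. The walks from $y$ and from $z$ both pass within $2\delta$ of $p_{k+1},\dots,p_1$. So for $i\le k$ each moves to $p_i$ with probability at least $1/K$, whatever happened before. Coupling the walks shows that
\begin{equation}\label{eq:tv}
\|m(v,y)-m(v,z)\|_{\mathrm{TV}}\le(1-1/K)^k.
\end{equation}

If $d(v,x),d(v,y)\ge2L$, choose $a$ and $b$ independently according to $m(v,x)$ and $m(v,y)$. Let $\phi_{xy}(v)$ be the probability that $v$ lies on a tight geodesic from $B(a,2\delta)$ to $B(b,2\delta)$. For other $v$ put $\phi_{xy}(v)=0$. This function is equivariant and symmetric in $x,y$. Let $c_t$ be the point at distance $t$ from $x$ on a tight geodesic $[x,y]$. Then $\phi_{xy}(c_t)=1$ for $2L\le t\le d(x,y)-2L$.

Conversely, let $\phi_{xy}(v)>0$ and $t=d(x,v)$. Then $v$ lies on a tight geodesic $[a',b']$, where $a'$ and $b'$ are within $3\delta$ of the points at distance $L$ from $v$ on $[v,x]$ and $[v,y]$. The four-point inequality gives $(x|y)_v\le2\delta$. By thinness, $d(v,c_t)\le5\delta$, $d(a',c_{t-L})\le4\delta$ and $d(b',c_{t+L})\le8\delta$. By (B) there are at most $K$ such $v$ for each $t$.

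We have $(y|z)_v\ge(y|z)_x-d(x,v)$. Sum $|\phi_{xy}(v)-\phi_{xz}(v)|$ over all orderings of the given triples and all $v\in B(x,(y|z)_x-h_0)$. By (\ref{eq:tv}) the sum is less than $1$ for some $h_0\in\Oh(\log n)$. So some threshold $\tau\in(0,1)$ separates none of these pairs of values. Put $\Cyl(x,y)=\{v\mid\phi_{xy}(v)>\tau\}$. Then $\Cyl(x,y)$ and $\Cyl(x,z)$ agree on the ball just mentioned.

For $u,v\in\Cyl(x,y)$ say that $u$ \emph{precedes} $v$ if $d(u,v)>20\delta$ and $d(x,u)<d(x,v)$. Exchanging $x$ and $y$ reverses this relation. The \emph{height} of $v$ is the number of its predecessors minus the number of its successors. The slices are the non-empty level sets, ordered by height. If $d(x,v)>d(x,u)+20\delta$, then $v$ is higher than $u$. Together with the description of the support of $\phi_{xy}$, this gives the first two assertions.

Finally, let $d(x,v)\le(y|z)_x-h_0-20\delta$. Then $v$ has the same predecessors and the same $20\delta$-neighbours in both cylinders. Its two heights thus differ by a constant, namely the difference of the cardinalities of the cylinders. The last assertion follows with $h=h_0+40\delta$.
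\end{proof}

\subsection{Lifting to a tree}
As in \cite{DG}, we lift equations to a group acting on a tree. Choose a constant $\ell$ such that every union of $\ell$ consecutive slices has diameter at least $L_0$. Let $\kappa\ge L_0$ bound the cardinality and the diameter of such unions. Let $\cW$ be the graph whose vertices are all sets of at most $\kappa$ vertices of $\cX$ with diameter between $L_0$ and $\kappa$. Two distinct sets are adjacent if their distance is at most a constant $\kappa'$. Fix a vertex $\omega$ of $\cW$.

To $g\in G$ associate the sequence consisting of $\omega$, the unions of $\ell$ consecutive slices of $\Cyl(o,go)$ in their order, and $g\omega$. We take $\kappa'$ so large that three things hold. These sequences are paths, after repetitions are omitted. Every vertex is within distance $1$ of the orbit of $\omega$. If a finite subgroup $F\le\ov G$ fixes two vertices of $\cW$, then an element of its normalizer moves one of them within distance $1$ of the other. The last requirement can be met by (C).

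Let $T$ be the universal cover of $\cW$, with a base vertex over $\omega$. Let $\wt G$ be the group of pairs consisting of an element of $G$ and a lift of its action to $T$. It maps onto $G$, and it contains $Z$ as a normal subgroup acting trivially on $T$. The path associated with $g$ determines a lift $\wt g\in\wt G$, and the lift of $g^{-1}$ is $\wt g^{\,-1}$. If $|g|$ is bounded, then so is the displacement of the base vertex under $\wt g$.

\begin{lemma}\label{lem:lift}
Given $n$ relations $g_1g_2g_3=1$ in $G$, the cylinders can be chosen so that for each of them $\wt g_1\wt g_2\wt g_3=tkt^{-1}$, where $t,k\in\wt G$, the image of $k$ in $G$ is trivial, and $k$ moves the base vertex by $\Oh(\log n)$.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:cyl} to the triples $(x,y,z)=(o,g_1o,g_1g_2o)$. The three paths form a loop in $\cW$. Cancel their common parts at the corners. Since $(y|z)_x+(x|z)_y=d(x,y)$, only $\Oh(\log n)$ edges of each side remain. So the product moves some vertex of $T$ by $\Oh(\log n)$. That vertex is within distance $1$ of the orbit of the base vertex.
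\end{proof}

From now on the edges of $T$ are subdivided at their midpoints.

\begin{lemma}\label{lem:free}
Let $G^\circ$ be a normal subgroup of finite index in $G$. There is a normal subgroup $\Phi$ of $\wt G$ which acts freely on $T$, maps into $G^\circ$, and has finite quotient $Q=\wt G/\Phi Z$. In the $Q$-graph $\Lambda=\Phi\backslash T$, the components of all subgraphs $\Lambda^F$ with $F\le Q$ have bounded diameter.
\end{lemma}
\begin{proof}
By (A), the group $V=\wt G/Z$ acts on $T$ with stabilizers of bounded finite order. So it is virtually free \cite[Thm.~IV.1.6]{DD}. Choose a normal subgroup $N$ of finite index in $\wt G$ which contains $Z$ in its centre and has $N/Z$ free. There is a retraction $r:N\to Z$. The homomorphism $x\mapsto\prod_{g\in\wt G/N}g\,r(g^{-1}xg)\,g^{-1}$ from $N$ to $Z$ is $\wt G$-equivariant, and on $Z$ it is the power with exponent $[\wt G:N]$. Let $\Phi$ be the intersection of its kernel with the preimage of $G^\circ$. Then $\Phi$ is normal, $\Phi\cap Z=1$, and $\Phi Z$ has finite index. Since $\Phi$ embeds into $N/Z$, it acts freely.

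A component of $\Lambda^F$ is the image of a subtree $T^E$, where $E\le V$ is a finite lift of $F$. If $T^E$ contains no original vertex, it is a point. Let $u,v$ be original vertices of $T^E$, and let $\ov E$ be the image of $E$ in $\ov G$. Some $g$ normalizing $\ov E$ moves the image of $v$ in $\cW$ to the image of $u$ or to a neighbour. Lift $g$ to $g'\in V$ so that $g'v$ is $u$ or the corresponding neighbour. The edge between the two images is fixed by $\ov E$, so $E$ fixes $g'v$. Now $E$ and $g'Eg'^{-1}$ fix the same vertex and have the same image in $\ov G$. Vertex stabilizers of $V$ embed into $\ov G$, so the two groups are equal.

Hence every vertex of $T^E$ is at bounded distance, within $T^E$, from a translate of $u$. These translates have at most $|Q|$ images in $\Lambda$. So the component is covered by $|Q|$ of its balls of bounded radius.
\end{proof}

\subsection{Reduction to bounded displacement}
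Fix a normal subgroup $G^\circ$ of finite index. In the next statement every variable is constrained to a given coset of $G^\circ$, and some variables are distinguished as \emph{parameters}.

\begin{proposition}\label{prop:red}
For every $\rho$ there are a constant $\rho'$ and a non-deterministic polynomial time algorithm as follows. Its input is a system $\cS$ over $G$. A run either fails or outputs a system $\cS'$ and an SLP which expresses the variables of $\cS$ in generators of $G$ and variables of $\cS'$. The variables of $\cS'$ are the parameters, variables ranging over $Z$, and further variables called \emph{short}.
\begin{enumerate}
\item The SLP turns every solution of $\cS'$ into a solution of $\cS$ with the same parameters.
\item If $\cS$ has a solution with $|y|\le\rho$ for all parameters $y$, then some output $\cS'$ has a solution with the same parameters and with $|u|\le\rho'$ for all short variables $u$.
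\end{enumerate}
\end{proposition}
\begin{proof}
Take $\Phi$, $Q$ and $\Lambda$ from Lemma~\ref{lem:free}. The group $\wt Q=\wt G/\Phi$ contains $Z$ with quotient $Q$. Fix a transversal of $Z$ in $\wt Q$, and a finite presentation of $\wt Q$ whose generators include the transversal and a basis of $Z$.

For a $Q$-graph $D$ define a groupoid $\mathbb G(D)$. An arrow from $u$ to $v$ is a pair $(w,q)$, where $q\in\wt Q$ and $w$ is a homotopy class of paths from $u$ to $qv$. The product is $(w,q)(w',q')=(w\cdot qw',qq')$. This groupoid is generated by the edges of $D$ and by a copy of the generators of $\wt Q$ at each vertex. Defining relations are the relators of $\wt Q$ at each vertex, and $qe=(qe)q$ for generators $q$ and edges $e$. So a morphism $\lambda:\mathbb G(D)\to G$ is a solution of $\Oh(|D|)$ equations of bounded length. The group of $\mathbb G(\Lambda)$ at the base vertex is $\wt G$.

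We may assume that $\cS$ consists of $n$ equations $x_1x_2x_3=1$ and $x=y$, where the $x_i$ are variables or their inverses and $y$ is a parameter, a generator or $1$. The \emph{lifted equations} are $x_1x_2x_3=tkt^{-1}$ and $x=\wt y$, with new symbols $t,k$ for each triangle.

The algorithm guesses a $Q$-graph $D$ of polynomial size with a base vertex. For each symbol $s$ of the lifted equations it guesses an arrow $\xi_s=(w_s,q_s)$ at the base vertex, with $q_s$ in the transversal and $w_s$ given by an SLP of polynomial size. It checks that the path components satisfy the lifted equations. This takes polynomial time, by the compressed word problem for free groups. The output $\cS'$ has a short variable for each generator of $\mathbb G(D)$ and a variable $\zeta_s\in Z$ for each symbol. Its equations say the following.
\begin{itemize}
\item The short variables define a morphism $\lambda$ which is the identity on the copy of $Z$ at the base vertex.
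\item The elements $\zeta_sq_s$ satisfy the lifted equations in $\wt Q$. The algorithm checks this modulo $Z$. What remains are equations in $Z$, and these can be written over $G$, because conjugation by $q_s$ acts on $Z$ like conjugation by an element of $G$.
\item We have $\zeta_k\lambda(\xi_k)=1$ and $\zeta_{\wt y}\lambda(\xi_{\wt y})=y$. For this purpose $w_k$ and $w_{\wt y}$ are guessed as explicit words.
\end{itemize}
The output SLP is $x=\zeta_x\lambda(\xi_x)$. The algorithm also guesses cosets for the new variables and checks the constraints of $\cS$ by evaluating this SLP in $G/G^\circ$.

For a solution of $\cS'$ the arrows $\zeta_s\xi_s$ satisfy the lifted equations. Applying $\lambda$ proves the first assertion.

For the second assertion, lift the given solution to $\wt G$ by Lemma~\ref{lem:lift}. Keep the elements $k$ and $\wt y$, and keep the $\wt Q$-components of all $x$ and $t$. The path components of the $x$ and $t$ then solve a twisted system over $\Lambda$ of size $\Oh(n\log n)$. By Theorem~\ref{thm:twisted} this system has a formal solution of polynomial size. By Lemma~\ref{lem:free}, every new edge with stabilizer $F$ can be sent to a path of bounded length in $\Lambda^F$, and this can be done equivariantly. We obtain a solution with a polynomial size SLP in a $Q$-subgraph $D\subseteq\Lambda$ of polynomial size. The new elements of $\wt G$ agree with the old ones modulo $\Phi$, so the constraints are respected.

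The graph $\Lambda$ itself has bounded diameter. Join the base vertex to every other vertex by a path of bounded length, and use these paths to retract $\mathbb G(\Lambda)$ onto $\wt G$. Let $\lambda$ be the composition with $\wt G\to G$. The generators of $\mathbb G(D)$ retract to elements of bounded displacement in $T$. So their images have bounded displacement in $\cX$.
\end{proof}

\section{Hyperbolic groups}
\begin{theorem}\label{thm:hyp}
Let $G$ be a hyperbolic group, possibly with torsion. Solvability of systems of equations over $G$ is in NP. Every solvable system has a solution given by an SLP of polynomial size.
\end{theorem}
\begin{proof}
We may assume that $G$ is infinite. Let $\cX$ be a Cayley graph and $Z=1$, and call all geodesics tight. Conditions (A) and (B) are clear. For (C), note that $v^{-1}Fv$ and $w^{-1}Fw$ are conjugate subgroups contained in the ball of radius $r$. There are finitely many such pairs. So $v^{-1}Fv=cw^{-1}Fwc^{-1}$ for some $c$ of bounded length, and $g=vcw^{-1}$ is as required.

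Run the algorithm of Proposition~\ref{prop:red} with $G^\circ=G$ and no parameters. Guess the short variables in the finite ball of radius $\rho'$, and check the equations of $\cS'$ using the word problem of $G$.
\end{proof}

\section{Mapping class groups}
In this section a surface $Y$ is compact, connected and oriented, of genus $g$, with $b$ boundary circles and $p$ interior marked points. Its complexity is $\xi(Y)=3g-3+b+p$. The group $\Mod(Y)$ fixes the boundary pointwise and may permute the marked points. Braid groups arise when $Y$ is a disc. We use \cite{FM} for standard facts.

\subsection{The curve graph}
Let $\xi(Y)\ge1$. Parametrize the boundary circles, and let $G$ be the larger mapping class group which may permute them, respecting the parametrizations. It contains $\Mod(Y)$ with finite index. Let $Z$ be generated by the boundary twists. Then $\ov G=G/Z$ has finite index in the mapping class group of the surface with punctures in place of boundary circles. Let $\cX$ be the curve graph, which is the Farey graph if $\xi(Y)=1$. It is hyperbolic and has infinite diameter \cite{MM1}.

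\begin{lemma}\label{lem:adm}
The action of $G$ on $\cX$ is admissible.
\end{lemma}
\begin{proof}
Curves at distance at least $3$ fill $Y$. Their common stabilizer in $\ov G$ is finite, and finite subgroups have bounded order. This is (A).

For $\xi(Y)\ge2$ we use the tight geodesics of Masur and Minsky in the form given by Bowditch. By \cite[Thm.~1.2]{Bow}, see also \cite{Webb1}, there are constants $k,K$ with the following property. If $c$ lies on a geodesic $[a,b]$ at distance more than $\rho+k$ from $a$ and $b$, then at most $K$ vertices of $B(c,2\delta)$ lie on tight geodesics from $B(a,\rho)$ to $B(b,\rho)$. Away from the two balls, these geodesics stay within $2\delta$ of $[a,b]$. So (B) follows.

For $\xi(Y)=1$ we use all geodesics. The Farey graph has no induced cycle of length greater than $3$ and no clique of size $4$. Hence at most three vertices of a ball are adjacent to a given component of its complement. So all geodesics between two distant balls pass through one of three vertices in each of them. For the same reason, the geodesics between two fixed vertices contain at most three vertices at each distance from the start. This gives (B).

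For (C) we use the barycenters of Durham, Minsky and Sisto \cite{DMS}. To every subset of bounded size in a mapping class group they assign a point of its hierarchical hull, equivariantly up to bounded error. Let $F$ move $v$ by at most $r$. Choose $g$ with $go$ near $v$, and let $u\in\ov G$ be near the barycenter of $Fg$. Then $u^{-1}Fu$ lies in a ball of bounded radius for the word metric. Moreover, $uo$ is near a geodesic between two points of $Fgo$, and hence near $v$. Do the same for $w$, and conclude as in the proof of Theorem~\ref{thm:hyp}.
\end{proof}

\begin{lemma}\label{lem:fill}
One can attach finitely many $G$-orbits of $2$-cells to $\cX$ so that every loop of length $n$ bounds a van Kampen diagram with $\Oh(n)$ cells.
\end{lemma}
\begin{proof}
For $\xi(Y)=1$ use the triangles of the Farey tessellation. For $\xi(Y)\ge3$ this is Webb's linear combinatorial isoperimetric inequality for the curve complex \cite{Webb2}.

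Let $\xi(Y)=2$. By hyperbolicity it suffices to fill loops of bounded length with bounded area. We show that for each $n$, all but finitely many orbits of loops of length $n$ split into two shorter loops. We may assume that the loop is embedded. If all subsurface projection distances between its vertices are bounded in terms of $n$, then so are their intersection numbers \cite{CR,Wat}. Such loops form finitely many orbits.

Otherwise two vertices $w,w'$ have distant projections to a proper subsurface $W$. Projections of adjacent curves which both meet $W$ are uniformly close \cite{MM2}. So the two arcs of the loop between $w$ and $w'$ contain vertices $u$ and $v$, respectively, which miss $W$. In complexity $2$ only one curve misses a subsurface of complexity $1$. Hence $W$ is an annulus. Its core $\beta$ is equal or adjacent to $u$ and to $v$, and it intersects $w$ and $w'$. The graph $\cX$ has no embedded cycle of length $4$, because two distinct curves have at most one common neighbour. Therefore both arcs from $u$ to $v$ have length at least $3$. The path from $u$ to $v$ through $\beta$ splits the loop into two shorter ones.
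\end{proof}

For a vertex $\alpha$ let $M_\alpha\le G$ be the image of $\prod_i\Mod(Y_i)$, where the $Y_i$ are the one or two components of $Y$ cut along $\alpha$. The kernel of this map is generated by $T_+T_-^{-1}$, where $T_\pm$ are the twists about the two copies of $\alpha$ \cite[Thm.~3.18]{FM}. For an edge $e$ define $M_e$ in the same way by cutting along both curves if $\xi(Y)\ge2$, and put $M_e=Z$ if $\xi(Y)=1$. These groups have finite index in the respective stabilizers. They depend equivariantly on the vertex or edge, and $M_e\le M_\alpha$ if $\alpha$ is an end of $e$.

\subsection{Induction on the surface}
An orientation preserving embedding $\iota:W\to Y$ is \emph{essential} if the marked points of $W$ are the preimages of those of $Y$, and no circle of $\iota(\partial W)$ bounds a disc with at most one marked point. It induces $\iota_*:\Mod(W)\to\Mod(Y)$, and $\xi(W)\le\xi(Y)$. If $\xi(Y)\ge1$, then either $\iota$ is isotopic to a homeomorphism, or $\xi(W)<\xi(Y)$ and $\iota(W)$ misses some curve.

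A \emph{signature} consists of finitely many pairwise non-homeomorphic surfaces, finitely many essential embeddings between them, and a normal subgroup of finite index in each of their mapping class groups. In a \emph{system} of this signature, every variable $u$ ranges over a coset of the chosen subgroup of some $\Mod(W)$. Every equation is an equation in some $\Mod(Y)$. Its letters are generators and \emph{terms} $\iota_*(u)^{\pm1}$.

\begin{proposition}\label{prop:elim}
Fix a signature, and let $Y$ be a surface of maximal complexity in it, with $\xi(Y)\ge1$. There is a non-deterministic polynomial time reduction of solvability to a fixed signature in which $Y$ is replaced by surfaces of smaller complexity. The reduction provides an SLP for the eliminated variables.
\end{proposition}
\begin{proof}
Variables from $\Mod(Y)$ occur only in equations over $Y$. There they occur in terms which are conjugations by fixed elements of $G$. Every other term in these equations lies in $M_\alpha$ for one of finitely many curves $\alpha$, so its displacement is bounded. We regard these terms as parameters and guess their cosets modulo a normal subgroup $G^\circ$ of finite index in $G$ which refines the given constraints. This imposes coset constraints on the variables inside the terms. Now apply Proposition~\ref{prop:red}. As the parameters keep their values, the equations over other surfaces are not affected.

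Fix a finite connected subcomplex $\cC$ of the complex in Lemma~\ref{lem:fill}. It shall contain a cell from every orbit, the curves $\alpha$ just mentioned, the vertex $o$, and the images of $o$ under the generators of $G$ and their inverses. There is a finite set $R\subseteq G$ with the following property:
\begin{equation}\label{eq:frame}
\text{if a vertex or edge $s$ lies in $g\cC\cap g'\cC$, then } g^{-1}g'\in M_{g^{-1}s}\,R.
\end{equation}
Following a path from $o$ to $uo$, we see that an element with $|u|\le\rho'$ is a bounded product of generators and of elements of groups $M_\alpha$ with $\alpha\in\cC$. Guess the shape of this product for each short variable. An unknown element of $M_\alpha$, of $M_e$ or of $Z$ is a product of terms whose variables belong to surfaces of smaller complexity, annuli included. Guess their cosets, and check that these imply the required constraints. It remains to treat equations $s_1\cdots s_n=1$ in $G$, where each $s_i$ is a generator or a term supported in the complement of a curve of $\cC$.

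Consider a solution of such an equation, and put $g_i=s_1\cdots s_i$. Let $v_i=g_{i-1}\alpha$ if $s_i$ is a term supported off $\alpha$, and let $v_i=g_{i-1}o$ if $s_i$ is a generator. Then $v_i\in g_{i-1}\cC\cap g_i\cC$. Join $v_i$ to $v_{i+1}$, cyclically, by a path of bounded positive length in $g_i\cC$. The resulting loop bounds a diagram $\Delta$ of size $\Oh(n)$. Draw a ray outwards from each $v_i$. The plane is then divided into the faces of $\Delta$ and $n$ outer regions. Give the outer region along the $i$-th path the \emph{frame} $g_i$. Give every face a frame $g$ such that its image lies in $g\cC$.

In the dual graph, label the edge from a region with frame $g$ to a region with frame $g'$ by $g^{-1}g'$. The labels across the rays are the $s_i$. By (\ref{eq:frame}), the label across an edge of $\Delta$ is $ht$, with $t\in R$ and $h\in M_e$ for an edge $e$ of $\cC$. We treat each $h$ as a new unknown. Around every vertex of $\Delta$ the product of the labels is $1$. These \emph{vertex equations} are the boundaries of the faces of a planar diagram with boundary word $s_1\cdots s_n$. So they imply the given equation, whatever the values of the unknowns are.

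Let $f_1,\dots,f_k$ be the frames around a vertex with image $v$. All $f_j^{-1}v$ lie in $\cC$. Put $\alpha=f_1^{-1}v$. By (\ref{eq:frame}) there are $t_j\in R^{-1}$ with $f_jt_j\in f_1M_\alpha$. The vertex equation is equivalent to
\[
\prod_{j=1}^{k}t_j^{-1}(f_j^{-1}f_{j+1})\,t_{j+1}=1,
\]
with indices modulo $k$. Every factor lies in $M_\alpha$. The terms in the label $f_j^{-1}f_{j+1}$ are conjugated here by fixed mapping classes, and they become terms supported off $\alpha$. The rest of the factor is therefore a constant in $M_\alpha$, taken from a fixed finite set. Each of the new terms factors through an essential embedding into a component $Y_i$ of $Y$ cut along $\alpha$. Lift the constants to $\prod_i\Mod(Y_i)$. The vertex equation then says that a product in this group equals $(T_+T_-^{-1})^m$ for some integer $m$. We regard $m$ as a variable in the mapping class group of an annulus, and obtain one equation over each $Y_i$.

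The reduction guesses the planar diagram $\Delta$, the edges $e$, the curves $\alpha$, and the constants $t$ and $t_j$. It checks in a fixed finite table that the terms miss $\alpha$ and that the constants lie in $M_\alpha$. It outputs the equations over the $Y_i$. Every solution of an output gives a solution of the input, and a solvable input has a solvable output. Only finitely many surfaces and embeddings occur, independently of the input.
\end{proof}

\begin{theorem}\label{thm:mcg}
Let $H$ be a subgroup of finite index in $\Mod(Y)$ for some surface $Y$. Solvability of systems of equations over $H$ is in NP. Every solvable system of size $n$ has a solution given by an SLP of size $n^{\Oh(1)}$, and hence a solution of word length $2^{n^{\Oh(1)}}$.
\end{theorem}
\begin{proof}
If $\xi(Y)\le0$, then $\Mod(Y)$ is finite, free abelian or $\mathrm{SL}_2(\mathbb Z)$. So linear algebra or Theorem~\ref{thm:hyp} applies.

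Otherwise guess the cosets of the variables modulo the normal core of $H$, and apply Proposition~\ref{prop:elim} until no surface of positive complexity is left. The number of applications depends only on $H$, so the total time is polynomial. The remaining surfaces have boundary and complexity at most $0$. Their mapping class groups are free abelian. We are left with linear equations and congruences over $\mathbb Z$. These can be solved in polynomial time, and the binary expansions of a solution give an SLP.

Substitute backwards through the reductions. At each stage an SLP over $G$ whose value lies in $\Mod(Y)$, or finally in $H$, is rewritten over generators of this subgroup. The Reidemeister--Schreier process does this with one copy of each rule per coset.
\end{proof}

\subsection{Completeness and an application}
\begin{corollary}
Let $H$ be a hyperbolic group or a subgroup of finite index in some $\Mod(Y)$. If $H$ is not virtually abelian, then solvability of systems of equations over $H$ is NP-complete. This applies to the braid groups and pure braid groups on at least three strands.
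\end{corollary}
\begin{proof}
Let $\ov H$ be $H$ in the hyperbolic case, and otherwise the image of $H$ modulo boundary twists. Choose $a\in H$ whose image has infinite order, respectively is pseudo-Anosov. Choose $t\in H$ such that no non-trivial powers of $a$ and $tat^{-1}$ commute in $\ov H$. The centralizer of $a$ in $\ov H$ contains $\langle a\rangle$ as a central subgroup of some finite index $k$. By transfer, $x^k=a^{\tau(x)}$ defines a homomorphism $\tau$ from this centralizer to $\mathbb Z$.

The equations $[x,a]=1$ and $[x,\,tx^{-1}at^{-1}]=1$ force $\tau(x)\in\{0,k\}$. Both $x=1$ and $x=a$ solve them. For three such variables, $xx'x''=a$ forces exactly one value of $\tau$ to be $k$. This encodes the NP-complete problem positive 1-in-3-SAT.
\end{proof}

\begin{corollary}
For every fixed number of strands, quasipositivity of braids is in NP.
\end{corollary}
\begin{proof}
Let $\beta$ have exponent sum $e$, which is at most its length. Then $\beta$ is quasipositive if and only if $e\ge0$ and the equation $\prod_{i=1}^e x_i\sigma_1x_i^{-1}=\beta$ is solvable, where $\sigma_1$ is the first Artin generator.
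\end{proof}

\begin{remark}\label{rem:open}
Proposition~\ref{prop:short} preserves equations, but it need not preserve reduced paths or the non-triviality of a variable. For this reason our results concern systems of equations, and with them positive Boolean formulae. They do not cover the inequalities in the conjecture of \cite{DKM}, and they give no bound for word equations over free monoids.
\end{remark}

\end{document}
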